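\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Persistent nodal lines in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

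\begin{document}

\begin{abstract}
On a closed analytic surface of negative curvature, we show that the common zero set of infinitely many independent Laplace eigenfunctions is a finite union of points and closed geodesics. This extends to negative curvature the theorem of Bourgain and Rudnick on the flat torus. For hyperbolic surfaces we determine exactly which curves occur, and in higher dimensions we obtain a power saving over the Weyl law.
\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to establish the following.

\begin{theoremintro}\label{thm:main}
Let $M$ be a closed real-analytic Riemannian surface of negative curvature, and let $\varphi_1,\varphi_2,\dots$ be infinitely many linearly independent eigenfunctions of the Laplacian.

Then the set on which all the $\varphi_j$ vanish is a finite union of points and closed geodesics.
\end{theoremintro}

\noindent Manifolds are connected, and eigenfunctions are normalized by $-\Delta\varphi=\lambda^2\varphi$ and $\norm{\varphi}_{L^2}=1$. We call $\lambda$ the frequency. A set is \emph{persistent} if infinitely many independent eigenfunctions vanish on it.

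\subsubsection*{Remarks}\leavevmode
\begin{enumerate}
\item The sequence can be arbitrarily sparse, and it is not assumed to equidistribute.
\item Points and closed geodesics both occur, see \S\ref{ssec:examples}.
\item The curvature assumption is used only through the Anosov property of the geodesic flow.
\end{enumerate}

Two problems lie behind this result. The first, raised by Bourgain and Rudnick, is to determine the persistent hypersurfaces of a manifold. They solved it for the standard flat two-torus.

\begin{theoremintro}[Bourgain--Rudnick \cite{BR}]
A real-analytic curve in $\R^2/\mathbb{Z}^2$ is persistent if and only if it is a segment of a closed geodesic.
\end{theoremintro}

\noindent In negative curvature, the earlier results that we know of restrict either the curve or the eigenfunctions. Jung \cite{Jung} treated geodesic circles and closed horocycles on hyperbolic surfaces. Ghosh, Reznikov and Sarnak \cite{GRS} treated Hecke--Maass forms on special curves of the modular surface. Toth and Zelditch \cite{TZ21} treated hypersurfaces satisfying asymmetry and control conditions, after discarding a set of eigenfunctions of density zero. Galkowski and Zelditch \cite{GZ} allow all curves and all eigenfunctions, but their lower bound is for the Dirichlet and Neumann data together, so it does not prevent vanishing.

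The second problem is to count the zeros of an eigenfunction along a curve. Following Toth and Zelditch \cite{TZ09}, an analytic arc $c$ is \emph{good} if there is $C$ such that $\norm{\varphi\circ c}_{L^2}\geq e^{-C\lambda}$ for all eigenfunctions of large frequency. A good arc carries $O(\lambda)$ zeros, and the difficulty is to verify goodness. We deduce Theorem~\ref{thm:main} from a strong form of goodness for every arc that is not a geodesic.

\begin{theoremintro}\label{thm:good}
Let $M$ be as in Theorem~\ref{thm:main}, and let $c\colon[0,L]\to M$ be a unit speed analytic arc that is not a geodesic. For every $\ve>0$, all eigenfunctions of sufficiently large frequency satisfy
\[
\norm{\varphi\circ c}_{L^2}\geq e^{-\ve\lambda}
\qquad\text{and}\qquad
\#\{s:\varphi(c(s))=0\}\leq\Big(\frac L\pi+\ve\Big)\lambda .
\]
\end{theoremintro}

\noindent In constant curvature we can treat geodesics as well, which gives a complete description of both the persistent arcs and the good arcs.

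\begin{theoremintro}\label{thm:hyp}
Let $M=\Gamma\backslash\bH^2$ be a closed orientable hyperbolic surface. For an analytic arc $c$, the following are equivalent:
\begin{enumerate}
\item[(i)] $c$ is persistent;
\item[(ii)] $c$ is not good;
\item[(iii)] $c$ lifts into a geodesic of $\bH^2$ whose reflection generates, together with $\Gamma$, a discrete group.
\end{enumerate}
\end{theoremintro}

\noindent In dimension $n\geq 3$ we do not prove finiteness in general. We do obtain a power saving over the Weyl law, which has order $\lambda^n$.

\begin{theoremintro}\label{thm:higher}
Let $M$ be a closed real-analytic $n$-manifold of negative curvature. Let $H\subset M$ be a connected analytic hypersurface, possibly a small piece, which is not contained in a closed immersed totally geodesic hypersurface. Then for some $\delta>0$, the eigenfunctions of frequency at most $\lambda$ that vanish on $H$ span a space of dimension $O(\lambda^{n-\delta})$.
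\end{theoremintro}

\subsubsection*{Proof Outline}
The strategy has a parallel in the work of Filip, Fisher and Lowe \cite{FFL} on totally geodesic hypersurfaces. They place infinitely many special objects in a single analytic set. Analyticity gives that set an extra dimension, and one extra dimension is enough for the dynamics of the geodesic flow to apply.

We gain a dimension twice. The first gain resembles theirs: the common zero set is analytic, so if it is infinite it contains a curve $H$. The unit vectors tangent to $H$ form a curve in the unit tangent bundle $UM$, which is one dimension short of a transversal to the flow. The second gain comes from the complexification $H_\C$, on which the continued eigenfunctions still vanish. Each nonreal point of $H_\C$ determines a real unit vector. Unless $H$ is a geodesic, these vectors sweep out a surface that is somewhere transverse to the flow.

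The value of an eigenfunction at a real point mixes waves from all directions, and these can cancel. At a nonreal point, the value is the pairing with a single wave packet. We show that vanishing on $H_\C$ therefore leaves asymptotically no mass on an open subset of $UM$. This contradicts a theorem of Dyatlov, Jin and Nonnenmacher \cite{DJ,DJN}, which is the deep dynamical input.

Complexifying the curve is also central to \cite{BR} and \cite{TZ09}. The closest precedent is the work of El-Hajj and Toth \cite{ET}, who used it to show that strictly convex curves in planar domains are good for quantum ergodic sequences. The use of subharmonic limits in \S\ref{ssec:growth} follows Zelditch \cite{Z07,Z14}. The step that we add is Proposition~\ref{prop:control}, an estimate for an individual eigenfunction from an arbitrarily small complex transversal, valid for every analytic metric.

\section{Preliminaries from microlocal analysis}

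\paragraph{Outline of section}
The dynamical inputs are stated in \S\ref{ssec:anosov}, and the facts about wave packets in \S\ref{ssec:packets}. In \S\ref{ssec:tubes} we express the complex values of an eigenfunction through wave packets. Our reference for the semiclassical calculus is \cite{Zw}.

\subsection{Eigenfunctions and Anosov flows}\label{ssec:anosov}

\subsubsection{Setup}
Let $M$ be a closed real-analytic Riemannian manifold of dimension $n\geq2$. We identify $TM$ with $T^*M$, and write $g_t$ for the geodesic flow on $UM$ and $\gamma_v$ for the geodesic with initial vector $v$. For an eigenfunction of frequency $\lambda$ we put $h=1/\lambda$, and $\Op(a)=\Op_h(a)$ denotes the quantization of a symbol $a$. Constants never depend on the eigenfunction.

\begin{theorem}[Control on surfaces, \cite{DJN}]\label{thm:djn}
Suppose that $n=2$ and $g_t$ is Anosov. If $a\in C_c^\infty(T^*M)$ is not identically zero on $UM$, then there is $c_a>0$ such that $\norm{\Op(a)\varphi}\geq c_a$ for all eigenfunctions of large frequency.
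\end{theorem}

\subsubsection{Escape rate}\label{sssec:escape}
Suppose that $g_t$ is Anosov and $V\subset UM$ is open and nonempty. Then the set of vectors whose orbit avoids $V$ during $[0,T]$ has Liouville measure $O(e^{-\beta T})$ for some $\beta>0$. This is a special case of the large deviation bound for Anosov flows \cite{Kifer,Young}. It is needed only for Theorem~\ref{thm:higher}.

\subsection{Wave packets}\label{ssec:packets}

\subsubsection{Setup}
For $q=(x,\xi)\in T^*\R^m$ and a Schwartz function $b$, set
\[
W_qb(y):=h^{-m/4}e^{i\ip{\xi,y-x}/h}\,b\big((y-x)/\sqrt h\big).
\]

\begin{definition}[Gaussian family]
A family $G_z\in L^2(\R^m)$, depending on $h$ and on a point $z$ of a manifold, is a \emph{Gaussian family centered at $q(z)$} if for every $N$
\begin{equation}\label{eqn:gaussian}
G_z=e^{i\theta(z,h)}\sum_{0\leq j<2N}h^{j/2}\,W_{q(z)}b_{j,z}+O_{L^2}(h^N),
\end{equation}
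locally uniformly in $z$. Here $\theta$ is real and $b_{j,z}=p_{j,z}e^{-Q_z}$, where $Q_z$ is a quadratic form with positive definite real part, the $p_{j,z}$ are polynomials, and $p_{0,z}$ is a nonzero constant. The data $q,Q,p_j$ are smooth in $z$. On $M$ the definition is applied in a chart.
\end{definition}

\subsubsection{Invariance}\label{sssec:invariance}
An elliptic Fourier integral operator of order zero quantizing a local symplectomorphism $F$ takes a Gaussian family centered at $q(z)$ to one centered at $F(q(z))$. This is the standard propagation of coherent states. Indeed, such an operator is microlocally the product of an elliptic pseudodifferential operator and a Schr\"odinger propagator \cite[Ch.~11]{Zw}. For the first factor one expands the symbol at $q(z)$, and for the second see \cite{CR}.

\begin{lemma}[Averaging over centers]\label{lem:antiwick}
Let $b_q$ be a Schwartz function depending smoothly on $q\in\R^{2m}$, and let $\psi\in C_c^\infty(\R^{2m})$. Put $f(q):=\psi(q)\norm{b_q}^2$. Then for $u\in L^2(\R^m)$,
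\[
(2\pi h)^{-m}\int\psi(q)\,|\ip{u,W_qb_q}|^2\,dq=\ip{\Op(f)u,u}+O(\sqrt h)\norm u^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathcal W_q$ be the Wigner function of $b_q$, a Schwartz function on $\R^{2m}$ with integral $\norm{b_q}^2$. The operator $u\mapsto\ip{u,W_qb_q}W_qb_q$ has Weyl symbol $Y\mapsto(2\pi)^m\mathcal W_q((Y-q)/\sqrt h)$. So the left side is the quadratic form of the operator with Weyl symbol
\[
Y\mapsto\int\psi(Y-\sqrt h\,\eta)\,\mathcal W_{Y-\sqrt h\,\eta}(\eta)\,d\eta .
\]
This equals $f(Y)+O(\sqrt h)$, with all derivatives. The Calder\'on--Vaillancourt theorem finishes the proof.
\end{proof}

\subsection{Grauert tubes}\label{ssec:tubes}

\subsubsection{Setup}\label{sssec:leaves}
Geodesics extend holomorphically to a strip, with values in a complexification of $M$. For small $\tau_0$, the map $V\mapsto\exp_x(-iV)$ is a real-analytic diffeomorphism from $\{V\in TM:|V|<\tau_0\}$ onto a complex neighborhood $X$ of $M$, see \cite{GS,LS}. We write
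\[
x(z):=x,\qquad\rho(z):=|V|,\qquad\kappa(z):=V/|V|\in UM,
\]
the last being defined on $X\setminus M$.

Since $\gamma_v(s-i\tau)=\gamma_{g_sv}(-i\tau)$, the complexified geodesics form a real-analytic foliation of $X\setminus M$. Its leaves are the preimages of the flow lines under the submersion $\kappa$. A point $z\notin M$ of a complex hypersurface $\Sigma\subset X$ is \emph{transversal} if $\Sigma$ is transverse to the leaf through $z$. At such a point $\kappa|_\Sigma$ is an immersion transverse to the geodesic flow. Note that $\dim_\R\Sigma=\dim UM-1$.

\subsubsection{The heat kernel}
Let $r^2(z,y)$ be the holomorphic extension of the squared distance near the diagonal. Fix a cutoff $\chi$ on $M\times M$ that equals $1$ near the diagonal and is supported close to it. We use the following result of Golse, Leichtnam and Stenzel \cite[Thm.~0.1]{GLS}. If $\tau_0$ is small, the heat kernel $E(t,\cdot,y)$ extends holomorphically to $X$, and for some $\beta>0$
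\begin{equation}\label{eqn:heat}
E(t,z,y)=(4\pi t)^{-n/2}\chi(x(z),y)\,e^{-r^2(z,y)/4t}A(t,z,y)+O(e^{-\beta/t}),
\end{equation}
uniformly for $z\in X$, $y\in M$ and $0<t<1$. The amplitude has a uniform asymptotic expansion $\sum_k A_k(z,y)t^k$ with holomorphic coefficients, and $A_0$ does not vanish.

In particular every eigenfunction has a holomorphic extension $\varphi^\C$ to $X$, and
\begin{equation}\label{eqn:reproduce}
e^{-t\lambda^2}\varphi^\C(z)=\int_ME(t,z,y)\varphi(y)\,dy .
\end{equation}

\begin{lemma}[Complex values are wave packet coefficients]\label{lem:values}
There is a Gaussian family $G_z$, for $z\in X\setminus M$, centered at $\kappa(z)$, such that for all eigenfunctions and locally uniformly in $z$,
\[
e^{-\lambda\rho(z)}\varphi^\C(z)=h^{-n/4}\ip{\varphi,G_z}+O(h^\infty).
\]
\end{lemma}

\begin{proof}
Write $z=\exp_x(-i\tau v)$ with $|v|=1$. Take $t=h\tau/2$ in \eqref{eqn:heat} and \eqref{eqn:reproduce}, and multiply by $e^{-\tau/2h}$. This gives the formula, with
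\[
\overline{G_z(y)}=h^{-n/4}(2\pi\tau)^{-n/2}\chi(x,y)\,e^{-\Phi(y)/h}A(h\tau/2,z,y),
\qquad
\Phi(y):=\frac{r^2(z,y)+\tau^2}{2\tau}.
\]
For real $V$, the function $y\mapsto r^2(\exp_xV,y)$ has value $\ip{V,V}$ and differential $-2\ip{V,\cdot}$ at $y=x$. Continuing to $V=-i\tau v$ gives $\Phi(x)=0$ and $d\Phi(x)=i\ip{v,\cdot}$. For small $\tau_0$ the function $\re r^2(z,\cdot)$ is $C^2$-close to $\dist(x,\cdot)^2$, hence strictly convex on a ball containing the support of $\chi(x,\cdot)$. So $\re\Phi(y)\geq\dist(x,y)^2/C$ there. Expanding $\Phi$ and the $A_k$ at $y=x$ now yields \eqref{eqn:gaussian}, with center $v$.
\end{proof}

Applying the lemma on $\{\rho=\tau\}$ and then the maximum principle, we obtain for each $\tau\in(0,\tau_0)$
\begin{equation}\label{eqn:upper}
\sup_{\rho\leq\tau}|\varphi^\C|\leq C_\tau\lambda^{n/4}e^{\lambda\tau}.
\end{equation}

\subsubsection{Subharmonic limits}\label{sssec:hartogs}
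We recall \cite[Thm.~4.1.9]{Hor}. Let $u_j$ be subharmonic functions on a connected open set, locally uniformly bounded above. Then either $u_j\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{loc}$ to a subharmonic function $u$. Along that subsequence,
\[
\limsup_j\,\sup_K(u_j-f)\leq\sup_K(u-f)
\]
for every compact set $K$ and continuous function $f$.

\section{Proof of the Main Theorem}

\subsection{Proof outline}
For an analytic hypersurface $H$ with local defining function $f$, let $H_\C$ be the zero set of the holomorphic extension of $f$, taken in a small neighborhood of $H$. If $\varphi$ vanishes on $H$, then $\varphi^\C$ vanishes on $H_\C$. The argument has three steps, of which the first two hold in every dimension and for every analytic metric.
\begin{description}
\item[Step 1] If $H$ is not totally geodesic, then $H_\C$ has transversal points (\S\ref{ssec:geometry}).
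\item[Step 2] The values of $\varphi^\C$ on $H_\C$ near a transversal point control the mass of $\varphi$ on an open subset of $UM$ (\S\ref{ssec:control}).
\item[Step 3] On a surface, Theorem~\ref{thm:djn} then determines the growth of $\varphi^\C$ along $H_\C$ (\S\ref{ssec:growth}).
\end{description}

\subsection{Geometry of analytic hypersurfaces}\label{ssec:geometry}

\begin{lemma}[Existence of transversal points]\label{lem:transversal}
Suppose that the second fundamental form of $H$ is nonzero at $p$. Then every neighborhood of $p$ in $H_\C$ contains a complex conjugate pair of transversal points.
\end{lemma}

\begin{proof}
Choose a unit vector $v\in T_pH$ on which the second fundamental form is nonzero. Then $f\circ\gamma_v$ has a zero of order exactly two at $0$. Changing the sign of $f$, we may assume that its second derivative there is positive. Fix a small closed disc around $0$ in $\C$ that contains no other zero, and on whose real diameter the second derivative stays positive.

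Let $v'$ be a unit vector close to $v$, based at a point where $f>0$, with $df(v')=0$. On the real diameter, $f\circ\gamma_{v'}$ is convex with a positive minimum at $0$. By Rouch\'e's theorem it has two zeros in the disc, counted with multiplicity. They are not real, so they are complex conjugate and simple. A simple zero is a transverse intersection of the complexified geodesic with $H_\C$.
\end{proof}

\begin{lemma}[Totally geodesic zeros close up]\label{lem:closed}
If a nonzero analytic function on $M$ vanishes on a connected totally geodesic hypersurface $H$, then it vanishes on a closed immersed totally geodesic hypersurface containing $H$.
\end{lemma}

\begin{proof}
The hyperplanes tangent to germs of totally geodesic hypersurfaces form an analytic subset of the Grassmann bundle \cite[\S3.2]{FFL}. The parallel translate of such a hyperplane along a geodesic tangent to it stays in this set for short times, and hence for all times. So $H$ extends to a complete immersed totally geodesic hypersurface $N$, which injects into the Grassmann bundle. The function vanishes on $N$ by analyticity.

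Distinct sheets of $N$ through a point are transverse, so the multiple points have measure zero in $N$. The volume of $N$ is therefore at most the $(n-1)$-dimensional measure of a compact proper analytic set, which is finite. Since $N$ is complete, with bounded curvature and injectivity radius bounded below, it is compact.
\end{proof}

\subsection{Control from a complex transversal}\label{ssec:control}

\begin{proposition}[Control from a transversal]\label{prop:control}
Let $z_0$ be a transversal point of a complex hypersurface $\Sigma\subset X$, and let $D$ be a neighborhood of $z_0$ in $\Sigma$. Then there is $a\in C_c^\infty(T^*M)$ with $a(\kappa(z_0))\neq0$ such that all eigenfunctions of large frequency satisfy
\[
\norm{\Op(a)\varphi}\leq C\lambda^{(n-1)/4}\sup_De^{-\lambda\rho}|\varphi^\C|+C\lambda^{-1/4}.
\]
\end{proposition}

\begin{proof}
We are free to shrink $D$. By Lemma~\ref{lem:values}, it suffices to prove
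\begin{equation}\label{eqn:sampling}
\norm{\Op(a)\varphi}^2\leq Ch^{1/2-n}\sup_{z\in D}|\ip{\varphi,G_z}|^2+Ch^{1/2}.
\end{equation}

\smallskip\noindent\textbf{Straightening the flow.}
The operator $P=-h^2\Delta-1$ is of real principal type. We use its normal form \cite[\S12.2]{Zw}. There is a local symplectomorphism $F$ to $T^*\R^n$ that takes $\kappa(z_0)$ to $0$ and the principal symbol of $P$ to $\xi_1$. There is also a bounded elliptic Fourier integral operator $T$ quantizing $F$, with microlocal inverse $T'$, such that $TP=hD_{x_1}T$ microlocally near these points.

Put $w:=T\varphi$. Then $\norm w\leq C$, and $hD_{x_1}w=O(h^\infty)$ microlocally near $0$. For $z\in D$,
\begin{equation}\label{eqn:transfer}
\ip{\varphi,G_z}=\ip{w,(T')^*G_z}+O(h^\infty).
\end{equation}
By \S\ref{sssec:invariance}, $(T')^*G_z$ is a Gaussian family centered at $F(\kappa(z))$. Since $\kappa(z)\in UM$, this center has $\xi_1=0$.

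Write $x=(x_1,x')$ and $\xi=(\xi_1,\xi')$, and let $q(z)\in\R^{2n-2}$ consist of the coordinates $(x',\xi')$ of the center. The flow lines are now the $x_1$-lines. So transversality says that $z\mapsto q(z)$ is a diffeomorphism near $z_0$, and we use $q$ as a coordinate on $D$.

\smallskip\noindent\textbf{Removing the flow variable.}
Take cutoffs $\chi_0\in C_c^\infty(\R)$ and $\chi'\in C_c^\infty(\R^{2n-2})$ with small supports, both equal to $1$ near $0$. Set
\[
\tilde w:=\chi_0(hD_{x_1})\Op(\chi')w .
\]
These cutoffs commute with $D_{x_1}$, so $\chi_0(x_1)hD_{x_1}\tilde w=O_{L^2}(h^\infty)$. Let $I$ be an interval around $0$ on which $\chi_0=1$, and put $w_0:=\tilde w(0,\cdot)$. Integrating in $x_1$ gives
\begin{equation}\label{eqn:constant}
\tilde w(x_1,\cdot)=w_0+O_{L^2(\R^{n-1})}(h^\infty)\qquad\text{uniformly for }x_1\in I .
\end{equation}
In particular $\norm{w_0}\leq C$. Fix $\chi_1\in C_c^\infty(I)$ equal to $1$ near $0$.

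Insert the expansion \eqref{eqn:gaussian} of $(T')^*G_z$, with $N=n$, into \eqref{eqn:transfer}. If $D$ is small, each of the cutoffs changes the packets by $O(h^\infty)$. So we may replace $w$ first by $\chi_1(x_1)\tilde w$ and then by $\chi_1(x_1)w_0(x')$. Since the centers have $\xi_1=0$, integration in $x_1$ gives
\begin{equation}\label{eqn:reduced}
\ip{\varphi,G_z}=e^{-i\theta}h^{1/4}\sum_{0\leq j<2n}h^{j/2}\ip{w_0,W_qb'_{j,q}}+O(h^n).
\end{equation}
Here $b'_{j,q}$ is the integral of the $j$-th profile over its first variable. It is a Schwartz function on $\R^{n-1}$, smooth in $q$. Moreover $b'_{0,q}\neq0$, because a partial integral of $e^{-Q}$ is a nonzero multiple of a Gaussian.

\smallskip\noindent\textbf{Averaging over the transversal.}
Let $\psi$ be a real cutoff supported in $q(D)$ with $\psi(0)=1$. By Lemma~\ref{lem:antiwick}, each function $q\mapsto\ip{w_0,W_qb'_{j,q}}$ has norm $O(h^{(n-1)/2})$ in $L^2(\psi^2dq)$. Solving \eqref{eqn:reduced} for the term $j=0$, we find
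\[
h^{1-n}\int\psi^2\,|\ip{w_0,W_qb'_{0,q}}|^2\,dq\leq Ch^{1/2-n}\sup_{z\in D}|\ip{\varphi,G_z}|^2+Ch .
\]
Put $e(q):=\psi(q)\norm{b'_{0,q}}$, a smooth function with $e(0)\neq0$. By Lemma~\ref{lem:antiwick} again, the left side equals $(2\pi)^{n-1}\norm{\Op(e)w_0}^2+O(\sqrt h)$.

Finally, \eqref{eqn:constant} gives
\[
\norm{\chi_1(x_1)\Op(e)\,\chi_0(hD_{x_1})\Op(\chi')\,T\varphi}\leq C\norm{\Op(e)w_0}+O(h^\infty).
\]
The operator applied to $\varphi$ on the left is elliptic at $\kappa(z_0)$. So the elliptic estimate yields \eqref{eqn:sampling} for every $a$ supported close enough to that point.
\end{proof}

\subsection{Growth along a complexified arc}\label{ssec:growth}

\subsubsection{Setup}
Let $M$ and $c$ be as in Theorem~\ref{thm:good}. Extend $c$ to a holomorphic immersion of a thin open rectangle $\Omega\supset[0,L]$ into $X$, and put $\varrho:=\rho\circ c$. The vector $V$ of \S\ref{sssec:leaves} attached to $c(s+it)$ is analytic in $(s,t)$ and equals $-t\,c'(s)+O(t^2)$. After shrinking $\Omega$, we therefore have
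\begin{equation}\label{eqn:varrho}
\varrho(s+it)=|t|\,m(s,t),\qquad m\text{ analytic and positive},\quad m(s,0)=1 .
\end{equation}
In particular $c$ maps the open upper and lower halves $\Omega^\pm$ into $X\setminus M$.

\begin{proposition}[Maximal growth]\label{prop:growth}
For every sequence of eigenfunctions with $\lambda_j\to\infty$, the functions $u_j:=\lambda_j^{-1}\log|\varphi_j^\C\circ c|$ converge to $\varrho$ in $L^1_{loc}(\Omega)$.
\end{proposition}

\begin{proof}
The points of $\Omega^\pm$ that are not transversal form a real-analytic subset. By Lemma~\ref{lem:transversal} it is a proper subset of each half, so it is nowhere dense. Thus every closed disc $K\subset\Omega^\pm$ has a transversal point in its interior. Proposition~\ref{prop:control} and Theorem~\ref{thm:djn} give
\[
\sup_Ke^{-\lambda_j\varrho}|\varphi_j^\C\circ c|\geq C_K^{-1}\lambda_j^{-1/4}
\]
for large $j$. Hence $\liminf_j\sup_K(u_j-\varrho)\geq0$.

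By \eqref{eqn:upper}, the $u_j$ are locally uniformly bounded above, and $\limsup_j u_j\leq\varrho$. By \S\ref{sssec:hartogs}, every subsequence has a further subsequence converging to a subharmonic function $u\leq\varrho$, and $\sup_K(u-\varrho)\geq0$ for all discs $K$ as above. Since $u$ is upper semicontinuous, shrinking $K$ to a point gives $u=\varrho$ on $\Omega^\pm$. So the whole sequence converges to $\varrho$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:good}}
Take any sequence of eigenfunctions with $\lambda_j\to\infty$. The measure $\Delta u_j$ is $2\pi/\lambda_j$ times the counting measure of the zeros of $\varphi_j^\C\circ c$, and it converges weakly to $\Delta\varrho$. By \eqref{eqn:varrho}, $\Delta\varrho$ is twice the length measure on the real axis plus an absolutely continuous measure. Since $[0,L]$ is compact,
\[
\limsup_j\frac{2\pi}{\lambda_j}\,\#\{s\in[0,L]:\varphi_j(c(s))=0\}\leq\Delta\varrho([0,L])=2L .
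\]
This proves the bound on zeros.

Next suppose that $\sup_{[0,L]}|\varphi_j\circ c|\leq e^{-\ve\lambda_j}$ along a subsequence. Apply the two-constants theorem in a rectangle with base $[0,L]$. It gives $u_j\leq-\ve/2$ on a fixed disc in $\Omega^+$ near $L/2$, which contradicts $u_j\to\varrho\geq0$. So the supremum is at least $e^{-o(\lambda)}$. By Sobolev embedding, $\norm{\varphi}_{C^1}$ grows at most polynomially in $\lambda$, and hence
\begin{equation}\label{eqn:supL2}
\sup_{[0,L]}|\varphi\circ c|^3\leq C\lambda^C\norm{\varphi\circ c}_{L^2}^2 .
\end{equation}
The lower bound for the $L^2$ norm follows.\qed

\subsubsection{Last step}
We can now prove Theorem~\ref{thm:main}. Let $Z$ be the common zero set of the $\varphi_j$. All the $\varphi_j^\C$ are holomorphic on the same manifold $X$, so their common zero set is a complex analytic set. Hence $Z$ is a compact proper real-analytic subset of $M$. It is therefore a finite union of points and connected analytic curves \cite[\S2]{BM}.

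Eigenspaces are finite-dimensional, so $\lambda_j\to\infty$. By Theorem~\ref{thm:good}, each of these curves is a geodesic. By Lemma~\ref{lem:closed} it lies on a closed geodesic, and that closed geodesic is contained in $Z$ by analyticity.\qed

\subsection{Proof of Theorem~\ref{thm:hyp}}
It is clear that (i) implies (ii). When $c$ lifts into a geodesic, let $\sigma$ be the reflection in that geodesic, let $G$ be the group generated by $\Gamma$ and $\sigma$, and let $G^+$ be its orientation-preserving subgroup.

Assume (iii). The functions on $\bH^2$ that transform under $G$ by the orientation character form an infinite-dimensional closed subspace of $L^2(M)$, invariant under the heat semigroup. This subspace has a basis of eigenfunctions. They are odd under $\sigma$, so they vanish on $c$, and (i) holds.

Now assume (ii). By Theorem~\ref{thm:good}, $c$ is a geodesic. Call a sequence \emph{negligible} if it is $O(e^{-C\lambda_j})$ for every $C$. There are eigenfunctions with $\lambda_j\to\infty$ for which $\norm{\varphi_j\circ c}_{L^2}$ is negligible. We lift them to $\bH^2$.

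\subsubsection{Approximate invariance}
By \eqref{eqn:supL2}, \eqref{eqn:upper} and the two-constants theorem, $\varphi_j^\C\circ c$ is negligible on a complex disc around the midpoint of the arc. The function $\psi_j:=\varphi_j+\varphi_j\circ\sigma$ has Cauchy data $(2\varphi_j,0)$ along $c$. The function $e^{\lambda_jt}\psi_j(x)$ is harmonic on $\bH^2\times\R$, and this equation does not depend on $j$. So the estimate in the linear Cauchy--Kovalevskaya theorem shows that $\psi_j^\C$ is negligible on a fixed complex open set.

The functions $\lambda_j^{-1}\log|\psi_j^\C|$ are plurisubharmonic and uniformly bounded above on a connected tube around $\bH^2$. By \S\ref{sssec:hartogs}, applied in charts, they tend to $-\infty$ locally uniformly. Thus $\psi_j$ is negligible on compact sets. Writing elements of $G^+$ as words in $\Gamma$ and $\sigma$, we see that $\varphi_j\circ g-\varphi_j$ is negligible on compact sets for each fixed $g\in G^+$.

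\subsubsection{Discreteness}
Suppose that $G$ is not discrete. The Lie algebra of the closure of $G^+$ is nonzero and invariant under $\Ad\Gamma$, so $G^+$ is dense in $\mathrm{PSL}_2(\R)$. Choose a rotation $\alpha\in G^+$ about a point $o$, through an angle $\vartheta$ such that $\mu:=|e^{i\vartheta}-1|$ lies in $(0,\frac14)$.

Let $\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition at $o$. Choose $g_0=\exp Y_0\in G^+$ with $Y_0\neq0$ small and nearly in the direction of $\mathfrak p$, and define
\[
g_{k+1}=\exp Y_{k+1}:=\alpha g_k\alpha^{-1}g_k^{-1}.
\]
Then $Y_{k+1}=(\Ad\alpha-1)Y_k+O(|Y_k|^2)$. The map $\Ad\alpha-1$ kills $\mathfrak k$ and is a similarity of ratio $\mu$ on $\mathfrak p$. So $\mu/2\leq|Y_{k+1}|/|Y_k|\leq2\mu$, and the direction of $Y_k$ approaches $\mathfrak p$.

Let $B_R$ be the ball of radius $R$ about $o$. Put $d_j(g,R):=\sup_{B_R}|\varphi_j\circ g-\varphi_j|$ and $\ell_k:=\dist(o,g_ko)$. Since $\alpha$ preserves these balls,
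\[
d_j(g_{k+1},R)\leq2\,d_j(g_k,R+2\ell_k)+2\,d_j(\alpha,R+2\ell_k).
\]
Fix $R$ so that $B_R$ covers $M$. As $\sum\ell_k<\infty$, there is a negligible sequence $\delta_j$ such that $d_j(g_k,R)$ and $d_j(\alpha g_k\alpha^{-1},R)$ are at most $4^k\delta_j$ for all $k$.

Nonzero Killing fields in $\mathfrak p$ vanish nowhere. So for large $k$, the fields $Y_k/|Y_k|$ and $\Ad\alpha(Y_k)/|Y_k|$ form a uniformly nondegenerate frame on $B_R$. Taylor's formula gives
\[
\sup_M|\nabla\varphi_j|\leq C\,4^k\delta_j/|Y_k|+C\,|Y_k|\,\norm{\varphi_j}_{C^2}.
\]
Take $k=\lceil C'\log\lambda_j\rceil$ with $C'$ large. Since $\norm{\varphi_j}_{C^2}$ grows at most polynomially in $\lambda_j$, both terms tend to zero. This contradicts $\norm{\nabla\varphi_j}_{L^2}=\lambda_j$, and proves (iii).\qed

\subsection{Proof of Theorem~\ref{thm:higher}}
If $H$ is totally geodesic, then by Lemma~\ref{lem:closed} no eigenfunction vanishes on it. Otherwise, Lemma~\ref{lem:transversal} and Proposition~\ref{prop:control} give a symbol $a$, not identically zero on $UM$, such that
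\begin{equation}\label{eqn:hole}
\norm{\Op_{1/\lambda}(a)\varphi}\leq C\lambda^{-1/4}\qquad\text{whenever }\varphi|_H=0 .
\end{equation}
It suffices to bound the size of an orthonormal family of such eigenfunctions with frequencies in $[\Lambda/2,\Lambda]$. From now on $h:=1/\Lambda$.

Choose a nonzero real function $a_0\in C^\infty(UM)$ supported where $a\neq0$. Choose cutoffs $\chi_0,\chi_1\in C_c^\infty(0,\infty)$ with values in $[0,1]$, such that $\chi_0=1$ near $[\frac12,1]$ and $\chi_1=1$ on the support of $\chi_0$. Put
\[
b(x,\xi):=a_0(x,\xi/|\xi|)\,\chi_1(|\xi|).
\]
Rescaling $\xi$ by $\lambda/\Lambda$ does not change $b$ near $UM$, where $\varphi$ is microlocalized at the scale $1/\lambda$. So \eqref{eqn:hole} and the elliptic estimate give $\norm{\Op_h(b)\varphi}^2\leq Ch^{1/2}$.

Extend $g_t$ homogeneously. For small $\ve>0$, set
\[
T:=\ve\log\Lambda,\qquad f:=\int_0^Tb^2\circ g_t\,dt .
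\]
For $0\leq t\leq T$ the symbols $b^2\circ g_t$ are bounded in the class $S_{C\ve}$, in which each derivative costs a factor $h^{-C\ve}$. For these times Egorov's theorem holds with error $O(h^{1-C\ve})$ \cite[\S11.4]{Zw}. The propagator multiplies $\varphi$ by a phase, so $\ip{\Op_h(f)\varphi,\varphi}=O(h^{1/4})$.

There are a nonempty open set $V\subset UM$ and $\eta>0$ such that $f(x,\xi)\geq2\eta$ whenever $\chi_1(|\xi|)=1$ and the orbit of $\xi/|\xi|$ meets $V$ during $[1,T-1]$. Let $k$ be a smooth function equal to $1$ on $(-\infty,\eta]$ and to $0$ on $[2\eta,\infty)$, and put $e:=\chi_0(|\xi|)\,k(f)$. Then
\[
e^2+f/\eta-\chi_0(|\xi|)^2\geq0 .
\]
By the sharp G\aa rding inequality, every member of our family satisfies $\norm{\Op_h(e)\varphi}^2\geq\frac12$ once $\Lambda$ is large. The size of the family is therefore at most twice the squared Hilbert--Schmidt norm of $\Op_h(e)$. By \S\ref{sssec:escape}, this is bounded by
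\[
Ch^{-n}\operatorname{vol}\{e\neq0\}+C\leq C\Lambda^{n-\beta\ve}.
\]
Summing over dyadic values of $\Lambda$ completes the proof.\qed

\section{Examples and Further Directions}

\subsection{Examples}\label{ssec:examples}

\subsubsection{Geodesics and points}
Let $\iota$ be a nontrivial isometric involution of a surface $M$. The eigenfunctions with $\varphi\circ\iota=-\varphi$ span a uniformly dense subspace of the continuous odd functions, so their common zero set is the fixed set of $\iota$. For a reflection this is a union of closed geodesics. For the hyperelliptic involution of a hyperbolic surface of genus two, it consists of six points. Neither alternative can be removed from Theorem~\ref{thm:main}.

\subsubsection{Positive curvature}
On the round sphere, the normalized harmonics proportional to $(x_1+ix_2)^\ell$ are exponentially small on every parallel other than the equator. So the lower bound in Theorem~\ref{thm:good} fails without a dynamical hypothesis. Proposition~\ref{prop:control} still holds there, but the mass of these harmonics avoids the open set that it detects.

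\subsubsection{Finiteness in higher dimensions}
By \eqref{eqn:hole}, a persistent hypersurface that is not totally geodesic produces a semiclassical measure whose support is not all of $UM$. Kim and Miller \cite{KM} showed that on a closed hyperbolic manifold, the support of every semiclassical measure contains the unit tangent bundle of a closed immersed totally geodesic submanifold of dimension at least two. Together with Lemma~\ref{lem:closed}, this shows that a closed hyperbolic manifold of dimension at least three with no proper such submanifold has no persistent hypersurface.

\subsection{Directions for Future Work and Conjectures}
Theorem~\ref{thm:djn} is the only part of the proof of Theorem~\ref{thm:main} that is special to surfaces. Its analogue in higher dimensions, and in particular the quantum unique ergodicity conjecture, would give the following strengthening of Theorem~\ref{thm:higher}.

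\begin{conjecture}
On a closed analytic manifold of negative curvature, every persistent analytic hypersurface is totally geodesic.
\end{conjecture}

The complexification of a geodesic is a leaf, so it has no transversal points. For this reason our method does not decide which closed geodesics are persistent in variable curvature. Theorem~\ref{thm:hyp} suggests the answer.

\begin{conjecture}
On a closed analytic surface of negative curvature, every persistent closed geodesic lifts to the fixed set of an isometric reflection of the universal cover.
\end{conjecture}

\end{document}
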